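\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cA}{\mathcal A}
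\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Hausdorffness in all degrees and the comparison conjecture]{Hausdorffness in all degrees and the comparison conjecture for real spherical subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a real spherical subgroup of a real reductive group $G$, let $V$ be a Harish-Chandra module and let $V^\infty$ be its smooth globalization. We prove that $\oH_p(\fh,V^\infty\otimes\chi)$ is finite-dimensional and separated for all $p$ and all characters $\chi$ of $\fh$. We prove the same for Schwartz sections of an equivariant bundle on a variety with finitely many complex orbits.

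The comparison conjecture predicts that $\oH_p(\fh,V)\to\oH_p(\fh,V^\infty)$ is bijective. We prove it in all degrees whenever $H$ is stable under the Cartan involution, or is parabolically induced from such a subgroup. In particular, automatic continuity holds for these subgroups. We also show that the conjecture is false in general: for a self-normalizing spherical subalgebra of $\mathfrak{sp}_4(\R)$ it fails in degree zero, whichever maximal compact subgroup is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected reductive group over $\R$, with Cartan involution $\theta$ and maximal compact subgroup $K=G^\theta$. A Harish-Chandra module $V$ lies in its Casselman--Wallach globalization $V^\infty$, and the space $V^\omega$ of analytic vectors lies between the two. For a subalgebra $\fh\subset\fg$ and a character $\chi:\fh\to\C$ we get maps
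$$\Phi_p:\oH_p(\fh,V\otimes\chi)\to\oH_p(\fh,V^\infty\otimes\chi).$$

An algebraic subgroup $H\subset G$, or its Lie algebra $\fh$, is \emph{real spherical} if $H$ has an open orbit on $G/P$, where $P$ is a minimal parabolic subgroup. The \emph{comparison conjecture}, as stated by Aizenbud, Gourevitch, Kr\"otz and Liu \cite{AGKL}, says that for such $\fh$ and $\chi=0$ all $\Phi_p$ are isomorphisms. Its degree zero part is the problem of \emph{automatic continuity} of $\fh$-invariant functionals on $V$.

Automatic continuity is known for $\theta$-stable symmetric subgroups \cite{vdBD,BD}. The conjecture is known for the nilradical of $P$ \cite{HT,LLY}, and Xiao and Yu \cite{XY} recently proved its analogue for the nilradical of any parabolic subgroup. For non-symmetric reductive pairs there are degree zero results for particular representations, due among others to Frahm and \O rsted \cite{FO} and to Januszewski \cite{Jan}. The latter treats Rankin--Selberg and Gan--Gross--Prasad pairs and certain cohomologically induced modules. W.-W.~Li \cite[\S1.5]{Li} asked whether comparison holds in all degrees for reductive spherical subgroups. He proved it for $\mathrm{SL}_2$ and for $(K\cap H)$-admissible restrictions. Our first result answers this question, for all real spherical reductive subgroups.

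\begin{introthm}[See \S\ref{sec:compa}]\label{thm:A}
Let $\fh\subset\fg$ be a $\theta$-stable real spherical subalgebra. Then $\Phi_p$ is an isomorphism for all $V$, $\chi$ and $p$.

More generally, let $\fq=\fl\oplus\fu$ be a parabolic subalgebra with $\theta$-stable Levi factor $\fl$, and let $\fr\subset\fl$ be $\theta$-stable and real spherical. Then the same holds for $\fh=\fr\oplus\fu$ and all $\chi$ vanishing on $\fu$.
\end{introthm}

Every reductive subgroup is stable under some Cartan involution, so the first hypothesis only restricts the choice of $K$.

\begin{introcor}[See \S\ref{sec:compa}]\label{cor:B}
Let $H\subset G$ be a $\theta$-stable real spherical subgroup and $\chi$ a continuous character of $H$. Then every $(\fh,\chi)$-equivariant functional on $V$ extends continuously to $V^\infty$. Moreover, for all $p$, the natural map from $\oH_p(\fh,K\cap H;V\otimes\chi)$ to the Schwartz homology $\oH^{\Sc}_p(H;V^\infty\otimes\chi)$ of \cite{CS} is an isomorphism.
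\end{introcor}

For example, the multiplicity one theorems of \cite{SZ} for general linear, unitary and special orthogonal groups hold for all irreducible Harish-Chandra modules, with no continuity assumption.

Some condition on $K$ is needed. Let $G=\mathrm{SL}_2(\R)$, let $H\ne K$ be a conjugate of $K$, and let $V$ be a holomorphic discrete series. Then $V$ is free of rank one over $\cU(\fh)$, while $\oH_0(\fh,V^\infty)=0$. One may still hope that every real spherical subgroup admits a good $K$. This is not so.

\begin{introthm}[See \S\ref{sec:counter}]\label{thm:C}
Let $G=\mathrm{Sp}_4(\R)$, let $\fa\oplus\fn$ be a Borel subalgebra, and let $\fh=\fa\oplus[\fn,\fn]$. Let $\pi$ be a smooth spherical principal series with generic parameter. Then $\dim\oH_0(\fh,\pi)=4$. However, for every maximal compact subgroup $K$, the module $V$ of $K$-finite vectors of $\pi$ satisfies $\dim\oH_0(\fh,V)\ge6$.
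\end{introthm}

This $\fh$ is self-normalizing and spherical over $\C$. Thus Theorem \ref{thm:C} also disproves automatic continuity for self-normalizing subalgebras, which was expected in \cite[\S4]{AGKL}. The following does hold in general.

\begin{introthm}[See \S\ref{sec:flag}]\label{thm:D}
Let $\fh\subset\fg$ be real spherical. Then $\oH_p(\fh,V^\infty\otimes\chi)$ is finite-dimensional and separated for all $V$, $\chi$ and $p$. If $\chi$ vanishes on the Lie algebra of the unipotent radical of $H$, then $\oH_p(\fh,V^\omega\otimes\chi)\to\oH_p(\fh,V^\infty\otimes\chi)$ is an isomorphism.
\end{introthm}

The separated quotient of $\oH_0$ is finite-dimensional by \cite{KO}. In \cite{AGKL} the first assertion is proved for $p=0$ and tempered $\chi$, assuming that $H_\C$ has finitely many orbits on $G_\C/P_\C$. The erratum to that paper leaves open whether this assumption can be removed. Finally, we extend the main theorem of \cite{AGKL} from $p=0$ and tempered $\chi$ to all $p$ and $\chi$.

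\begin{introthm}[See \S\ref{sec:Schwartz}]\label{thm:E}
Let a linear algebraic group $\bH$ act on a smooth variety $\bX$ and on a vector bundle $\cE$ over it, all defined over $\R$. Suppose that $\bH(\C)$ has finitely many orbits on $\bX(\C)$. Then $\oH_p(\fh,\Sc(\bX(\R),\cE)\otimes\chi)$ is finite-dimensional and separated for every $p$ and every character $\chi$ of $\fh$.
\end{introthm}

Here finiteness of the number of real orbits would not suffice, by an example of Tauchi \cite{Tau}.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects the results that we quote, and a lemma on formal and convergent series.

In Section \ref{sec:Schwartz} we reduce the homology of Schwartz sections to the homology of Taylor series at single points. The filtration by orbits is that of \cite{AGKL}. The new point is to treat all transversal derivatives at once. This gives Theorem \ref{thm:E}.

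In Section \ref{sec:flag} we study Taylor series on $G/P$, where the relevant $\cD$-module need not be holonomic. We degenerate $\fh$ along a split torus and prove an integrality relation over the center of $\cU(\fg)$. This gives Theorem \ref{thm:D}.

In Section \ref{sec:compa} we compare $V$ with $V^\omega$. The passage through $V^\omega$ follows Hecht and Taylor \cite{HT}, and the use of an elliptic complex on $G/K$ follows Schmid \cite{Sch} and Bunke and Olbrich \cite{BO}. We show that formal solutions at the origin converge, and that local solutions extend across every sphere centered at the origin. Both facts come from Lemma \ref{lem:key}. In Section \ref{sec:counter} the same complex has two singular $H$-orbits, and this yields Theorem \ref{thm:C}.

\section{Preliminaries}\label{sec:prel}

Except in Corollary \ref{cor:B}, only the Lie algebra $\fh$ matters. So $\bH$ will be a connected linear algebraic group over $\R$, and $H$ the identity component of $\bH(\R)$. The abelianization of $\bH$ is the product of a torus $\bT$ and a vector group. Hence every character of $\fh$ has the form
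\begin{equation}\label{=chi}
\chi=\chi_1+df,
\end{equation}
where $\chi_1$ is a complex linear combination of differentials of algebraic characters, and $f:H\to(\C,+)$ is an algebraic homomorphism. We call $\chi$ \emph{tame} if $f=0$. This is the condition in Theorem \ref{thm:D}.

We write $C(\fh,W)=\Lambda^\bullet\fh\otimes W$ for the Koszul complex of a module $W$. Every element of $\fh$ acts on it by a null-homotopic map. If a complex of Fr\'echet spaces, or of DFS spaces, has finite-dimensional homology, then its differentials have closed images by the open mapping theorem. Its homology is then separated, and dual to the cohomology of the continuous dual complex. So in Theorems \ref{thm:D} and \ref{thm:E} separatedness follows from finiteness.

\subsection{Globalizations}
We realize $G=\bG(\R)$ in $\mathrm{GL}_r(\R)$ so that $\theta(g)={}^tg^{-1}$. Write $\fg=\fk\oplus\fs$ and $P=MAN$, and identify $\fg$ with $\fg^*$ by the trace form. Let $\cU_i(\fg)$ be the standard filtration of the complex enveloping algebra, and $\cZ(\fg)$ its center. A real spherical subgroup has finitely many orbits on $G/P$ \cite{KrS}.

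A \emph{principal series} is the Harish-Chandra module of $C^\infty(G/P,\cE)$, where $\cE=G\times_P\sigma$ and $\sigma$ is an irreducible finite-dimensional representation of $P/N$. The functor $V\mapsto V^\infty$ is exact, and every irreducible $V$ is a quotient of a principal series \cite{Wal}. We also need the following.

\begin{thm}[\cite{Sch}, {\cite[\S2]{KSd}}]\label{thm:KS}
The functor $V\mapsto V^\omega$ is exact, and $\operatorname{Ext}^j_{\fg,K}(V,C^\infty(G))=0$ for $j>0$. Evaluation at $1$ identifies $\operatorname{Hom}_{\fg,K}(V,C^\infty(G))$ with the continuous dual $(V^\omega)'\subset V^*$. For a principal series, $V^\omega$ is the DFS space $C^\omega(G/P,\cE)$.
\end{thm}

\begin{lem}[cf.\ \cite{HT}]\label{lem:dev}
Let $F$ be an exact functor from Harish-Chandra modules to chain complexes in non-negative degrees. If $F(V)$ has finite-dimensional (respectively zero) homology for all principal series, then it does for all $V$.
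\end{lem}

\begin{proof}
Use induction on the degree $p$. We may assume that $V$ is irreducible, so $V=I/V'$ with $I$ a principal series. Now use the exact sequence $\oH_p(F(I))\to\oH_p(F(V))\to\oH_{p-1}(F(V'))$.
\end{proof}

\subsection{Schwartz sections}\label{sec:Nash}
We use the following facts, for which see \cite{AG} and \cite[\S2.2]{AGKL}. A finite open semi-algebraic cover of a Nash manifold admits a tempered partition of unity. A surjective Nash submersion has Nash sections over the members of such a cover. The compactly supported de Rham complex of a Nash manifold has finite-dimensional cohomology, and its inclusion into the Schwartz de Rham complex is a quasi-isomorphism.

Finally, let $Y$ be a closed Nash submanifold of $U$, with conormal bundle $N^*$, and put
$$\Sc_Y:=\Sc(U,\cE)/\Sc(U\setminus Y,\cE).$$
Borel's lemma says that $\Sc_Y$ is complete and separated for the filtration by order of vanishing along $Y$, with graded pieces $\Sc(Y,\Sym^kN^*\otimes\cE)$.

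\subsection{Formal and convergent series}
Let $C_n$, $n\ge n_*$, be finite-dimensional normed graded spaces, all in the same finite range of degrees. We call $n$ the \emph{weight}. Put
$$\widehat C=\prod_n C_n,\qquad C^{an}=\Big\{(u_n)\in\widehat C:\ \sum\|u_n\|t^n<\infty\text{ for some }t>0\Big\}.$$

\begin{lem}\label{lem:pert}
Let $d=\sum_{j\ge0}d_j$ be a differential on $\widehat C$, where $d_j:C_n\to C_{n+j}$ has norm at most $c^{j+1}(1+|n|)$. Suppose that for $n\ge n_0\ge1$ the complex $(C_n,d_0)$ has a contracting homotopy $s$ of norm at most $c/n$. Then $\widehat C$ has finite-dimensional homology, and $C^{an}\to\widehat C$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The subcomplexes of weights $\ge n_0$ in $\widehat C$ and $C^{an}$ have the same finite-dimensional quotient. It suffices to show that both are acyclic. On them $ds+sd=1+R$, where $R=\sum_{j\ge1}(d_js+sd_j)$. The $j$-th term raises the weight by $j$ and has norm at most $4c^{j+2}$. So $\sum(-R)^k$ converges formally, and also for the norm $\sum\|u_n\|t^n$ for all small $t$. Hence the null-homotopic chain map $1+R$ is bijective on both subcomplexes.
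\end{proof}

\section{Proof of Theorem \ref{thm:E}}\label{sec:Schwartz}

Let $\bH$ act on a smooth variety $\bX$, and assume only that $H$ has finitely many orbits on $X=\bX(\R)$. Let $\cE$ be a complex Nash bundle on $X$ with an analytic action of $H$. We require that the action is given by tempered functions in Nash trivializations, and that unipotent elements of stabilizers act unipotently on the fibers. This holds for algebraic equivariant bundles. By the Iwasawa decomposition it also holds for the bundles $G\times_P\sigma=K\times_M\sigma$ on $G/P$.

Let $\cA$ be the sheaf of analytic sections of $\cE$, and let $J_x$ be the $\fh$-module of formal Taylor series of sections at $x$.

\begin{prop}\label{prop:loc}
Suppose that $\oH_*(\fh,J_x\otimes\chi)$ is finite-dimensional for all $x\in X$.
\begin{enumerate}[(i)]
\item The space $\oH_*(\fh,\Sc(X,\cE)\otimes\chi)$ is finite-dimensional.
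\item Suppose also that $X$ is compact, that $\chi$ is tame, and that $\cA_x\otimes\chi\to J_x\otimes\chi$ induces an isomorphism on $\fh$-homology for all $x$. Then so does $C^\omega(X,\cE)\otimes\chi\to C^\infty(X,\cE)\otimes\chi$.
\end{enumerate}
\end{prop}

We will use a simple vanishing criterion.

\begin{lem}\label{lem:van}
Suppose that some $Z$ in the stabilizer $\fh_x$ acts invertibly on $\Lambda^\bullet\fh\otimes\Sym^kT_x^*X\otimes\cE_x\otimes\chi$ for all $k$. Then $\oH_*(\fh,J_x\otimes\chi)=0$. This happens if $df|_{\fh_x}\neq0$ in \eqref{=chi}.
\end{lem}

\begin{proof}
Such a $Z$ acts on the Koszul complex by a bijective null-homotopic map. If $df(Z')\ne0$ with $Z'\in\fh_x$, let $Z$ be the nilpotent part of $Z'$. Its only eigenvalue on the above spaces is $\chi(Z)=df(Z')$.
\end{proof}

\subsection{Case of a single orbit}\label{sec:orbit}
Let $Y=Hy$ be an orbit that is closed in an invariant open set $U$. Let $\cJ$ be the inverse limit of the jet bundles of $\cE$, restricted to $Y$. Its fibers are the $J_x$, and its Schwartz sections are defined as an inverse limit. Its canonical flat connection $\nabla$ gives the Spencer complex
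$$0\to\Sc_Y\to\Sc(Y,\cJ)\to\Sc(Y,\Omega_Y^1\otimes\cJ)\to\Sc(Y,\Omega_Y^2\otimes\cJ)\to\cdots.$$
This complex is exact. To see this, filter it by the form degree plus the order of vanishing of the jet. The filtration is complete by Borel's lemma. The $k$-th graded piece consists of the Schwartz sections of the exact sequence of bundles
$$0\to\Sym^kN^*\to\Sym^kT^*X|_Y\to\Omega^1_Y\otimes\Sym^{k-1}T^*X|_Y\to\cdots,$$
tensored with $\cE$.

The algebra $\fh$ acts on $\cJ$ fiberwise and commutes with $\nabla$. Put $\cC=C(\fh,\cJ\otimes\chi)$. We obtain a quasi-isomorphism
\begin{equation}\label{=Spencer}
C(\fh,\Sc_Y\otimes\chi)\to\operatorname{Tot}\Sc(Y,\Omega_Y^\bullet\otimes\cC).
\end{equation}

The group $H$ acts on the complex $\cC$ through $\Lambda^\bullet\fh$ and $\cJ$. A local Nash section of $H\to Y$ therefore gives a tempered isomorphism of $\cC$ with the constant complex $\cC_y$. The latter is the linear dual of a complex of vector spaces, so it is continuously homotopy equivalent to its homology. Thus the fiberwise homologies of $\cC$ form homogeneous bundles $\cW_q$ of finite rank, with tempered transition functions. By a partition of unity, the homology of $\Sc(Y,\Omega_Y^i\otimes\cC)$ for the Koszul differential is $\Sc(Y,\Omega_Y^i\otimes\cW_q)$. The same holds for compactly supported sections and for germs.

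So the right side of \eqref{=Spencer} is computed by a spectral sequence that starts with the Schwartz de Rham complexes of the flat bundles $\cW_q$. In particular, it is acyclic if $\oH_*(\fh,J_y\otimes\chi)=0$.

\begin{lem}\label{lem:DR}
The Schwartz de Rham complex of $\cW_q$ has finite-dimensional cohomology. If $\chi$ is tame, the inclusion of the compactly supported forms is a quasi-isomorphism.
\end{lem}

\begin{proof}
For $Z\in\fh$, the derivative of the $H$-action on sections of $\cC$ is the fiberwise action of $Z$ on $\Lambda^\bullet\fh\otimes\cJ$ minus the covariant derivative along the vector field of $Z$. On $\cW_q$ this fiberwise action is $-\chi(Z)$. Hence the local horizontal sections are
$$hy\mapsto \tilde\chi(h)\,h w,\qquad w\in(\cW_q)_y,$$
where $\tilde\chi$ is the multivalued character with differential $\chi$.

Let $\chi$ be tame. Then $\tilde\chi$ is a product of complex powers of algebraic characters $\psi_j$. Choose a finite cover of $Y$ with Nash sections of $H\to Y$, along which each $\psi_j$ takes values in a half-plane of $\C^\times$. On each member of the cover we get a tempered trivialization of $\cW_q$ by horizontal sections. Both claims now follow from \S\ref{sec:Nash} by Mayer--Vietoris.

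Now let $\chi=\chi_1+df$. By Lemma \ref{lem:van} we may assume that $f$ vanishes on $H_y$. Then $f$ descends to a submersion $Y\to f(H)\cong\R^k$. Let $Y_1$ be its zero fiber. Choose a polynomial section $t\mapsto u(t)$ of $f$ with values in the unipotent radical of $H$. The action of $u(t)$ identifies $Y$ with $\R^k\times Y_1$, and $\cW_q$ with the pullback of $\cW_q|_{Y_1}$. Our complex becomes the completed tensor product of the complex of $\cW_q|_{Y_1}$ and $k$ complexes of the form
$$\partial_t-c:\Sc(\R)\to\Sc(\R).$$
By Fourier transform, such an operator is injective with closed image of codimension at most one. So each of these $k$ factors is continuously homotopy equivalent to a space of dimension at most one. The argument of the tame case applies to $\cW_q|_{Y_1}$, since $f=0$ there.
\end{proof}

\subsection{General case}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
The module $\Sc(X,\cE)$ has a finite filtration with quotients $\Sc_Y$. So (i) follows from \eqref{=Spencer} and Lemma \ref{lem:DR}.

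For (ii), consider the complex of sheaves $\cF=C(\fh,\cA\otimes\chi)$. Taking jets maps $\cF|_Y$ to the total complex of the fine sheaves of smooth sections of $\Omega_Y^\bullet\otimes\cC$. By the Poincar\'e lemma for the $\cW_q$, evaluation of $0$-forms at $y$ is a quasi-isomorphism from the stalk of this total complex to $\cC_y$. The composite $\cF_y\to\cC_y$ is a quasi-isomorphism by hypothesis. So the total complex is a fine resolution of $\cF|_Y$. By \eqref{=Spencer} and Lemma \ref{lem:DR}, the natural map
$$R\Gamma_c(Y,\cF|_Y)\to C(\fh,\Sc_Y\otimes\chi)$$
is a quasi-isomorphism.

The inclusions $\cA\subset C^\infty$ and $C_c^\infty\subset\Sc$ map the triangle
$$R\Gamma_c(U\setminus Y,\cF)\to R\Gamma_c(U,\cF)\to R\Gamma_c(Y,\cF|_Y)$$
to the triangle of Koszul complexes of $\Sc(U\setminus Y,\cE)\to\Sc(U,\cE)\to\Sc_Y$. By induction on the number of orbits, $R\Gamma(X,\cF)\to C(\fh,C^\infty(X,\cE)\otimes\chi)$ is a quasi-isomorphism. Finally, $\cA$ has no higher cohomology, by the theorems of Cartan and Grauert.
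\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
On $\bX_\C$ consider the complex $C(\fh,\cE\otimes_{\mathcal O}\cD\otimes\chi)$ of locally free right $\cD$-modules. Its symbol is the Koszul complex of the moment map. This is exact outside the union of the conormal bundles of the finitely many complex orbits. So the complex has holonomic homology. Its tensor product over $\cD$ with $\widehat{\mathcal O}_x$ is $C(\fh,J_x\otimes\chi)$, which is thus the linear dual of the fiber at $x$ of the dual complex. Duality and inverse images preserve holonomicity \cite[Chapter 3]{HTT}. Hence $\oH_*(\fh,J_x\otimes\chi)$ is finite-dimensional, and Proposition \ref{prop:loc}(i) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:D}}\label{sec:flag}

Let $\fh\subset\fg$ be real spherical. Fix $\delta\in\fa$ whose eigenvalues on $\fn$ are positive integers. It defines a grading $\fg=\bigoplus\fg_j$ with $\fp=\fg_{\ge0}$. The lowest homogeneous components of the elements of $\fh$ span a graded subalgebra $\fh_0$, of the same dimension as $\fh$.

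\subsection{An integrality relation}
The next lemma is in the spirit of Knop's theorem that the center of the algebra of invariant differential operators is finite over $\cZ(\fg)$ \cite{Kn}. We give a direct proof.

\begin{lem}\label{lem:b}
Suppose that $\bG/\bH$ is quasi-affine. Then there are $m\ge1$ and $z_i\in\cZ(\fg)\cap\cU_i(\fg)$ such that
$$\delta^m+z_1\delta^{m-1}+\dots+z_m\in\fh_0\,\cU(\fg).$$
\end{lem}

\begin{proof}
Let $\cU(\fg)$ act on $\C[\bG]$ by right derivatives. For $\phi\ne0$, let $\phi_0$ be its component of lowest $\delta$-eigenvalue, and let $v(\phi)$ be that eigenvalue. Then $v$ is a valuation, invariant under left translations. Let $R=\C[\bG]^{\bH}$, and let $R_0$ be the span of the $\phi_0$ with $\phi\in R$. Then $R_0$ is a subalgebra, stable under left translations and killed by $\fh_0$.

\emph{Step 1: $v$ is linear in the highest weight.} Use a positive system compatible with $\fn$. Let $W\subset R$ be an irreducible left submodule, with highest weight $\lambda_W$. The sets $\{v\ge c\}$ are left submodules, so $v$ takes a single value $v(W)$ on $W\setminus0$. Choose a basis $\phi_i$ of $W^N$ that is orthonormal for an $M$-invariant inner product, and put $F_W=\sum|\phi_i|^2$ on $G$. This is an element of $R$. It is left $MN$-invariant, of $\fa$-weight $2\lambda_W|_\fa$. Lowest terms cannot cancel in a sum of squares, so $v(F_W)=2v(W)$.

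Suppose that $\sum n_W\lambda_W|_\fa=0$ with integers $n_W$. Then $\prod F_W^{n_W}$ is a $P\times H$-invariant rational function. It is constant, because there is an open double coset. Hence $\sum n_Wv(W)=0$. The weights $\lambda_W|_\fa$ lie in a lattice, so there is $\delta'\in\fa$ with $v(W)=\lambda_W(\delta')$ for all $W$. It follows that $v=\lambda(\delta')$ on all non-zero elements of the isotypic component $R_\lambda$.

\emph{Step 2: an operator killing $R_0$.} Consider
$$\prod_w\big(T-(w(\lambda+\rho)-\rho)(\delta')\big)=T^m+c_1(\lambda)T^{m-1}+\dots+c_m(\lambda),$$
where $w$ runs over the complex Weyl group. By the Harish-Chandra isomorphism, some $z_i\in\cZ(\fg)\cap\cU_i(\fg)$ acts by $c_i(\lambda)$ on $\C[\bG]_\lambda$ for every $\lambda$. Put $B=\delta^m+\sum z_i\delta^{m-i}$. By Step 1, $B\phi_0=0$ for $\phi\in R_\lambda$. These $\phi_0$ span $R_0$, so $BR_0=0$.

\emph{Step 3: $R_0$ is large.} Let $e=\dim\fg/\fh$ and $e'=\operatorname{trdeg}R_0$. By quasi-affinity, $R$ contains $e$ algebraically independent elements. Let $F\subset\C[\bG]$ be a finite-dimensional $\delta$-stable subspace containing them and $1$. Passing to lowest terms preserves the dimension of a subspace of $F^n$. Hence $\dim(R_0\cap F^n)\ge\binom{n+e}{e}$.

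Choose a transcendence basis of $R_0$, and an irreducible subvariety of $\bG_\C$ of dimension $e'$ on which it stays algebraically independent. Restriction to this subvariety is injective on $R_0$, since a non-zero ideal of the domain $R_0$ contains a non-zero polynomial in the basis. So $\dim(R_0\cap F^n)=O(n^{e'})$, and therefore $e'\ge e$.

Let $Y_1,\dots,Y_e$ be a basis of a complement to $\fh_0$ in $\fg$. Since $e'\ge e$ and $R_0$ is stable under left translations, there are $\phi_j\in R_0$ with $\phi_j(1)=0$ such that the matrix $(Y_i\phi_j(1))$ is the identity. Write $B\equiv\sum c_\alpha Y^\alpha$ modulo $\cU(\fg)\fh_0$. If $c_\alpha\ne0$ with $|\alpha|$ maximal, then $(B\phi^\alpha)(1)=\alpha!\,c_\alpha\ne0$, contradicting Step 2. Thus $B\in\cU(\fg)\fh_0$. Applying the principal anti-automorphism of $\cU(\fg)$ gives the lemma.
\end{proof}

\subsection{Homology of Taylor series}

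\begin{prop}\label{prop:jets}
Let $\cE=G\times_P\sigma$ and $x\in G/P$. Then $\oH_*(\fh,J_x\otimes\chi)$ is finite-dimensional. If $\chi$ is tame, then $\cA_x\otimes\chi\to J_x\otimes\chi$ induces an isomorphism on $\fh$-homology.
\end{prop}

\begin{proof}
After conjugating $H$ we may take $x$ to be the base point. By Lemma \ref{lem:van} we may assume that $df$ vanishes on $\fh\cap\fp$.

Replace $\bG$ by $\bG\times\bT$, with $\bH$ embedded diagonally. The subgroup stays real spherical. Now $\chi_1$ extends to $\fg$, and we absorb it into the $\fg$-module $J_x$. Also, every algebraic character of $\bH$ now extends to $\bG$. By Chevalley's theorem $\bH$ is then the stabilizer of a vector, so $\bG/\bH$ is quasi-affine and Lemma \ref{lem:b} applies.

In exponential coordinates, $J_x$ is the space of $\sigma$-valued power series on $\fg_{<0}$. The algebra $\fg$ acts by first order operators with polynomial coefficients, and $\cZ(\fg)$ acts by scalars. Give the coordinates on $\fg_{-j}$ the weight $j$. On the submodule $J^{pol}$ of polynomials, $\delta$ acts by the weight plus a constant, and $\fg_j$ raises weights by $j$. For the $\ell^1$-norm of the coefficients, an element of $\cU_i(\fg)$ has norm $O(n^i)$ on polynomials of weight $n$.

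Lift a homogeneous basis of $\fh_0$ to $\fh$. This identifies $C(\fh,J_x\otimes\chi)$ with $\widehat C$, where $C_n$ is the part of total weight $n$ in $\Lambda^\bullet\fh_0\otimes J^{pol}$. It identifies $C(\fh,\cA_x\otimes\chi)$ with $C^{an}$. The differential is a finite sum $\sum_{j\ge0}d_j$ with $\|d_j\|=O(n)$ on $C_n$. Since $df$ vanishes on the basis vectors of weight $\ge0$, it does not contribute to $d_0$. Thus $d_0$ is the differential of $C(\fh_0,J^{pol})$. It remains to find the homotopy required by Lemma \ref{lem:pert}.

The complex $C(\fh_0,\cU(\fg))$ is a free resolution of the right module $\cU(\fg)/\fh_0\cU(\fg)$. By the Poincar\'e--Birkhoff--Witt theorem it is strictly exact for the filtration whose $k$-th step in degree $q$ is $\Lambda^q\fh_0\otimes\cU_{k-q}(\fg)$. Put $D=\ad\delta\otimes1+1\otimes\delta$. The chain map $D^m+\sum z_iD^{m-i}$ raises the filtration by at most $m$, and it is zero on $\oH_0$ by Lemma \ref{lem:b}. The usual inductive construction therefore gives a $\cU(\fg)$-linear null-homotopy $s'$ with
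$$s'(\Lambda^q\fh_0\otimes1)\subset\Lambda^{q+1}\fh_0\otimes\cU_{m-1}(\fg).$$
We may replace $s'$ by its component of weight zero.

Now tensor with $J^{pol}$ over $\cU(\fg)$. On $C_n$ we get $d_0s'+s'd_0=b(n)$, where $b$ is a monic polynomial of degree $m$, and $\|s'\|=O(n^{m-1})$. For large $n$ take $s=s'/b(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
For principal series, combine Propositions \ref{prop:loc} and \ref{prop:jets}. Then apply Lemma \ref{lem:dev} to the functors $C(\fh,V^\infty\otimes\chi)$ and $C(\fh,(V^\infty/V^\omega)\otimes\chi)$.
\end{proof}

\section{The comparison theorem}\label{sec:compa}

Let $o\in G/K$ be the base point. For $x=go$ we identify $T^*_x(G/K)$ with $\fs_x=\Ad(g)\fs$ by the moment map. For a subalgebra $\fh\subset\fg$ put
$$\Sigma_x=\{\xi\in\fs_x\otimes\C:\ \xi\perp\fh\text{ and }\xi\text{ is a nilpotent matrix}\}.$$
Elements of $\fs_x$ are diagonalizable, so $\Sigma_x$ contains no non-zero real or purely imaginary element.

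\subsection{Nilpotent covectors}

\begin{lem}\label{lem:unst}
Let $\fh$ be real spherical. Then every homogeneous $H$-invariant polynomial $F$ on $\fg$ of positive degree vanishes on all $\Sigma_x$.
\end{lem}

\begin{proof}
We may assume that $F$ is real. Let $P'=M'A'N'$ be a minimal parabolic subgroup and let $\lambda\in\fa'$. The twisted cotangent bundle $G\times_{P'}(\lambda+\fn')$ is symplectic, with Lagrangian fibers and moment map $\mu[g,\eta]=\Ad(g)\eta$.

Let $\Lambda_Y$ be the part of $\mu^{-1}(\fh^\perp)$ over an $H$-orbit $Y\subset G/P'$. If non-empty, it is an affine bundle modeled on the conormal bundle of $Y$, so it has dimension $\dim G/P'$. Its tangent spaces are spanned by fiber directions and $\fh$-directions. The latter are symplectically orthogonal to $\Lambda_Y$, because the moment map of $H$ vanishes there. Hence $\Lambda_Y$ is Lagrangian.

The Hamiltonian flow of $F\circ\mu$ preserves $\mu^{-1}(\fh^\perp)$. This set is a finite disjoint union of the semi-algebraic manifolds $\Lambda_Y$, which all have the same dimension. So it coincides with $\Lambda_Y$ near each point of a dense subset of $\Lambda_Y$. At such points the flow is tangent to the Lagrangian $\Lambda_Y$. Hence $F\circ\mu$ is locally constant on $\Lambda_Y$. In particular, $F$ is constant on the affine space $(\lambda+\fn')\cap\fh^\perp$.

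Thus, for $\eta\in(\fa'+\fn')\cap\fh^\perp$, the value $F(\eta)$ is a homogeneous polynomial in the $\fa'$-component of $\eta$. This component has the same eigenvalues as $\eta$, and $\C[\fa']$ is integral over the ring generated by the traces of powers. So on this subspace $F$ satisfies an equation
$$F^k+c_1F^{k-1}+\dots+c_k=0,$$
where the $c_i$ are polynomials without constant term in the $\tr\eta^j$, $j\geq1$.

Multiply these equations over the finitely many $H$-conjugacy classes of $P'$. Every element of $\fs_x$ lies in some $\fa'$. So the resulting equation holds on $\fs_x\cap\fh^\perp$, and hence on its complexification. At a nilpotent element it says that a power of $F$ vanishes.
\end{proof}

\begin{lem}\label{lem:key}
Let $\fh$ be as in Theorem \ref{thm:A}.
\begin{enumerate}[(a)]
\item If $0\ne S\in\fs$ and $x=e^So$, then no $\xi\in\Sigma_x$ has $\Re\xi=S$.
\item If $\xi\in\Sigma_o$ and $[\xi,\bar\xi]\perp\fh\cap\fk$, then $\xi=0$.
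\end{enumerate}
\end{lem}

\begin{proof}
We have $\fu^\perp=\fq$ and $\fq\cap\fs\subset\fl$. So in (b) we have $\xi\in\fl_\C$. In a counterexample to (a) we would have $S\perp\fh$, hence $S\in\fl$, and then $e^{-S}\xi e^S\in\fq_\C\cap\fs_\C\subset\fl_\C$. We may therefore replace $(\fg,\fh)$ by $(\fl,\fr)$ and assume that $\fh$ is $\theta$-stable. Then $\bH(\C)$ is reductive and stable under Hermitian adjoints. By Lemma \ref{lem:unst}, the closure of the $\bH(\C)$-orbit of $\xi$ contains $0$.

(b) The adjoint of $\xi$ is $\bar\xi$. The element $[\xi,\bar\xi]\in\fk_\C$ is orthogonal to $\fs$, hence to all of $\fh$. By \cite{KN}, $\xi$ has minimal norm in its orbit. So $\xi=0$.

(a) Suppose that $\Re\xi=S$. Then $S\perp\fh$, and the nilpotent matrix $\eta=e^{-S}\xi e^S$ has the form $S+iS'$ with $S'$ real symmetric.

By the Hilbert--Mumford criterion, there is a Hermitian $\gamma\in\fh_\C$ such that $\xi$ lies in the sum of the positive eigenspaces of $\ad\gamma$. Let $\gamma_1>\dots>\gamma_k$ be the eigenvalues of $\gamma$, and let $E_j\subset\C^r$ be the sum of the first $j$ eigenspaces. Then $\xi E_j\subset E_{j-1}$. Let $\Pi_j(t)$ be the orthogonal projection onto $e^{-tS}E_j$, and put $\varphi_j(t)=\tr(S\Pi_j(t))$. Differentiating gives
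$$\varphi_j'(t)=-2\,\|(1-\Pi_j(t))\,S\,\Pi_j(t)\|_{HS}^2\le0.$$
The nilpotent matrix $\eta$ preserves $e^{-S}E_j$, so $\tr(\eta\Pi_j(1))=0$. Taking real parts gives $\varphi_j(1)=0$. Hence $\varphi_j(0)\ge0$. For $j=k$ we also get $\tr S=0$. Therefore
$$0=\tr(S\gamma)=\sum_{j<k}(\gamma_j-\gamma_{j+1})\varphi_j(0).$$
So every $\varphi_j$ vanishes on $[0,1]$, and $S$ preserves every $E_j$. Then $\eta S$ maps $E_j$ into $E_{j-1}$, and $0=\Re\tr(\eta S)=\tr S^2$. This contradicts $S\ne0$.
\end{proof}

\subsection{A complex on the symmetric space}\label{sec:complex}
In this subsection $\fh$ is any subalgebra. Choose a $K$-stable good filtration $F_\bullet V$. The graded $\Sym(\fs_\C)$-module $\operatorname{gr}V$ is supported on nilpotent elements. For large $j_0$, replace $F_j$ by $F_{j+j_0}$ for $j\ge0$, and by $0$ for $j<0$. The new graded module is the sum of a trivial module in degree $0$ and a shifted high truncation of the old one. So its minimal free resolution is linear \cite{EG}. Lifting this resolution $K$-equivariantly, we get a finite projective resolution $P_\bullet\to V$ with
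$$P_j=\cU(\fg)\otimes_{\cU(\fk)}\tau_j,\qquad\dim\tau_j<\infty,$$
whose differentials have order one.

The complex $\operatorname{Hom}_{\fg,K}(P_\bullet,C^\infty(G))$ consists of the smooth sections of the bundles $G\times_K\tau_j^*$ and of invariant first order operators between them. Its symbol is exact at non-nilpotent covectors. Its Taylor series at $o$ form the complex $P_\bullet^*$, which resolves the $\fg$-module $V^*$.

Twist this complex by $-\chi$, take $\fh$-cochains for the left action, and form the total complex. Let $\cT$ be the resulting complex of sheaves of \emph{analytic} sections on $G/K$, and let $\widehat\cT_o$ be the complex of Taylor series at $o$. The symbol of $\cT$ at $\xi$ is the tensor product of the previous symbol with the Koszul complex of $\xi|_\fh$. So it is exact for $\xi\notin\Sigma_x$.

In particular $\cT$ is elliptic. Its Laplacian is null-homotopic, and it is bijective on smooth germs modulo analytic germs, by local solvability and analytic regularity. So smooth sections compute $R\Gamma(G/K,\cT)$. By Theorem \ref{thm:KS}, the composite
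\begin{equation}\label{=two}
R\Gamma(G/K,\cT)\to\cT_o\to\widehat\cT_o
\end{equation}
induces on cohomology the restriction map
\begin{equation}\label{=res}
\oH^p(\fh,(V^\omega\otimes\chi)')\to\oH^p(\fh,(V\otimes\chi)^*).
\end{equation}

\begin{lem}\label{lem:prop}
The microsupport of $\cT$ lies in $\bigcup_x\Re\Sigma_x$. If $\fh$ has property (a) of Lemma \ref{lem:key}, then the first map in \eqref{=two} is a quasi-isomorphism.
\end{lem}

\begin{proof}
The complex $\cT$ is the restriction to $G/K$ of the corresponding holomorphic complex on a complexification. The microsupport of the latter lies in the set where the symbol is not exact \cite[Theorem 11.3.3]{KSa}. The restriction is non-characteristic, since $\Sigma_x$ has no non-zero imaginary element. The first claim follows by \cite[Proposition 5.4.13]{KSa}.

The function $\varrho(e^So)=\frac12\tr S^2$ is proper, and its differential at $e^So$ is $S$. By (a), $\pm d\varrho$ avoids the microsupport away from $o$. The microlocal Morse lemma \cite[Corollary 5.4.19]{KSa} gives $R\Gamma(G/K,\cT)\cong R\Gamma(\{\varrho<\epsilon\},\cT)$ for all $\epsilon>0$. Now let $\epsilon\to0$.
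\end{proof}

The next lemma adapts to complexes a convergence criterion of Kashiwara, Kawai and Sj\"ostrand \cite{KKS}.

\begin{lem}\label{lem:conv}
If $\fh$ has property (b) of Lemma \ref{lem:key}, then the second map in \eqref{=two} is a quasi-isomorphism.
\end{lem}

\begin{proof}
We may assume that $\ell=\dim\fs>0$. Use $\exp:\fs\to G$ to get coordinates on $G/K$ and to trivialize the bundles. Then $K$ acts linearly. Let $z_1,\dots,z_\ell$ be orthonormal coordinates on $\fs$. Write $\fh=\fh_\fk\oplus\fh'$, where $\fh_\fk=\fh\cap\fk$. Then
$$\widehat\cT_o=\bigoplus_{a,b,j}\Lambda^a\fh_\fk^*\otimes\Lambda^b(\fh')^*\otimes\tau_j^*\otimes\C[[z]].$$
Define the weight to be $b+j$ plus the degree in $z$. The differential does not lower weights. Give polynomials the $L^2$-norm on the unit sphere of $\fs_\C$. Then $\widehat\cT_o=\widehat C$ and $\cT_o=C^{an}$.

Let $T_\phi$ be the Toeplitz operator with symbol $\phi$ on the Hardy space of the sphere. On homogeneous polynomials of degree $k$ we have $\partial_i=(k+\ell-1)T_{\bar z_i}$. The differential has order one and analytic coefficients, so its components $d_j$ satisfy the bounds of Lemma \ref{lem:pert}.

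Up to a constant matrix, $d_0$ is the sum of three terms. These are the linear vector fields of $\fh_\fk$, the values at $o$ of the vector fields of $\fh'$, and the principal part at $o$ of the invariant differential. For continuous symbols, $T_\phi T_\psi-T_{\phi\psi}$ is compact \cite{Cob}, so its norm on $C_n$ tends to $0$. Hence
$$n^{-1}d_0=T_\kappa+o(1)\quad\text{on }C_n,$$
where $\kappa(z)$ is, up to signs, the differential of the tensor product of three complexes:
\begin{itemize}
\item $\Lambda^\bullet\fh_\fk^*$, with multiplication by the form $Z\mapsto\tr(Z[z,\bar z])$;
\item $\Lambda^\bullet(\fh')^*$, with multiplication by the form $Z\mapsto\tr(Z\bar z)$;
\item $\tau_\bullet^*$, with the symbol at the covector $\bar z$.
\end{itemize}
By (b), at every point of the sphere one of the three is exact. So $\kappa(z)$ is exact, and by compactness $\kappa\kappa^*+\kappa^*\kappa\ge2c$ for some $c>0$. It follows that $\square=d_0d_0^*+d_0^*d_0\ge cn^2$ on $C_n$ for large $n$. Then $d_0^*\square^{-1}$ is a contracting homotopy of norm $O(1/n)$, and Lemma \ref{lem:pert} applies.
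\end{proof}

\subsection{Comparison in all degrees}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The algebra $\fh$ is real spherical in $\fg$, and $\chi$ is tame. Let $V$ be a principal series. By Lemmas \ref{lem:key}, \ref{lem:prop} and \ref{lem:conv}, the maps \eqref{=res} are isomorphisms. By Theorem \ref{thm:D}, $C(\fh,V^\omega\otimes\chi)$ has finite-dimensional homology. So \eqref{=res} is the transpose of $\oH_p(\fh,V\otimes\chi)\to\oH_p(\fh,V^\omega\otimes\chi)$, and this map is an isomorphism. By Theorem \ref{thm:D} again, so is $\Phi_p$. For general $V$, apply Lemma \ref{lem:dev} to $C(\fh,(V^\infty/V)\otimes\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The first claim holds because, for every character, $\Phi_0$ is bijective and its target is finite-dimensional and separated.

Put $W=(V^\infty/V)\otimes\chi$. A locally finite or smooth Fr\'echet representation of $K\cap H$ is the sum of its $\fh_\fk$-invariants and a summand on which the Casimir element of $\fh_\fk$ is invertible. This decomposition passes to $\Lambda^i(\fh/\fh_\fk)\otimes W$. So there is a Hochschild--Serre spectral sequence
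$$\oH_p(\fh,\fh_\fk;W)\otimes\oH_q(\fh_\fk)\Rightarrow\oH_{p+q}(\fh,W)=0.$$
The lowest non-zero group $\oH_p(\fh,\fh_\fk;W)$ would survive, so all these groups vanish. Taking coinvariants of the finite group $\pi_0(K\cap H)$, we see that $V\otimes\chi$ and $V^\infty\otimes\chi$ have the same $(\fh,K\cap H)$-homology. For $V^\infty\otimes\chi$ this is the Schwartz homology \cite{CS}.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:counter}

Realize $G=\mathrm{Sp}_4(\R)$ with $\fa$ diagonal and with simple root vectors $E_1=e_{12}-e_{34}$ and $E_2=e_{23}$. Put $F_i={}^tE_i$ and $H_i=[E_i,F_i]$. The group $H=A[N,N]$ is diffeomorphic to $\R^4$. Let $\lambda\in\fa_\C^*$ be the parameter of $\pi$. We take $\pi$ irreducible and impose finitely many further conditions on $\lambda$ below. For $x\in G/K$, let $V_x\subset\pi$ be the space of vectors finite under the stabilizer of $x$. We must bound $\dim\oH_0(\fh,V_x)$ from below for all $x$.

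\subsection{The smooth homology}
The quotient of a Bruhat cell by $[N,N]$ is $\R^I$, where $I$ is a set of simple roots, through which $A$ acts. Only the open cell has $|I|=2$. So $H$ has four open orbits on $G/P$, and they are free. Each contributes $\oH_*(\fh,\Sc(H))$, which is $\C$ in degree zero by the de Rham theorem.

Choose a point $y$ in each of the remaining orbits. The projection of $\fh_y$ to $\fa$ is non-zero, so $\fh_y$ contains a non-nilpotent element $Z$. It has real eigenvalues on $\fh$ and on $T_y(G/P)$. Up to a real shift, it acts on $\cE_y$ by $\lambda(Z')$ for some non-zero $Z'\in\fa$. We require $\lambda(Z')\notin\R$. By Lemma \ref{lem:van} and \S\ref{sec:orbit}, these orbits contribute nothing. Therefore
\begin{equation}\label{=four}
\dim\oH_0(\fh,\pi)=4,\qquad\oH_p(\fh,\pi)=0\quad(p>0).
\end{equation}

\subsection{The singular orbits}
The group $H$ acts freely on $G/K$. The points $x(s,t)=\exp(-sE_1-tE_2)o$ form a global slice, so $G/K\cong H\times\R^2$. After translation to $o$, the complex covectors at $x(s,t)$ orthogonal to $\fh$ are
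$$\eta=a(E_1+F_1+sH_1)+b(E_2+F_2+tH_2)=
\begin{pmatrix}sa&a&0&0\\a&tb-sa&b&0\\0&b&sa-tb&-a\\0&0&-a&-sa\end{pmatrix}$$
with $a,b\in\C$. We have
\begin{align*}
\tfrac12\tr\eta^2&=2(1+s^2)a^2-2stab+(1+t^2)b^2,\\
\det\eta&=a^2\big((stb-(1+s^2)a)^2+s^2b^2\big).
\end{align*}
Let $\eta\ne0$ be nilpotent. The first expression is positive definite on $\R^2$, so after scaling we have $a=1$ and $b\notin\R$. Then
$$0=\det\eta-\tfrac12s^2\tr\eta^2=1-s^4-2stb.$$
This forces $(s,t)=(\pm1,0)$. So $\Sigma_x=\{0\}$ outside the two orbits through $x_\pm=x(\pm1,0)$.

Let $x$ lie outside these orbits. Give $V_x$ the filtration generated by its spherical vector. Then $\operatorname{gr}V_x$ is a quotient of $\C[\fs_x]/(\tr\xi^2,\tr\xi^4)$. By \cite{KR} the two have the same $K$-types, so they are equal. Since $\Sigma_x=\{0\}$, these two invariants and the four linear forms given by $\fh$ form a regular sequence in six variables. So the Koszul homology of $\operatorname{gr}V_x$ lies in degree zero and has dimension $2\cdot4$. Hence
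\begin{equation}\label{=eight}
\dim\oH_0(\fh,V_x)=8\qquad(x\notin Hx_+\cup Hx_-).
\end{equation}

\subsection{The stalks at the singular orbits}
Let $\cT$ be the complex of \S\ref{sec:complex} for $V=V_o$ and $\chi=0$. Its zeroth cohomology sheaf is $H$-equivariant, so it is the pullback of a sheaf $\cF$ on $\R^2$. Taylor expansion embeds the stalk $\cF_x$ into $\oH_0(\fh,V_x)^*$.

Away from $x_\pm$ the microsupport of $\cT$ lies in the zero section, by Lemma \ref{lem:prop}. So $\cF$ is locally constant there. Its rank is $8$, by \eqref{=eight} and Lemma \ref{lem:conv} applied with base point $x$.

By \S\ref{sec:complex} and Theorem \ref{thm:D}, the cohomology of $R\Gamma(G/K,\cT)$ is dual to $\oH_*(\fh,\pi)$. The group $\oH^1(\R^2,\cF)$ injects into the first hypercohomology of $\cT$. So \eqref{=four} gives $\dim\oH^0(\R^2,\cF)=4$ and $\oH^1(\R^2,\cF)=0$.

Cover $\R^2$ by the half-planes $U_\pm=\{\pm s>-\frac12\}$. Since $\cF$ is locally constant on $U_\pm\setminus\{x_\pm\}$, we have $\Gamma(U_\pm,\cF)=\cF_{x_\pm}$. The Mayer--Vietoris sequence reads
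$$0\to\C^4\to\cF_{x_+}\oplus\cF_{x_-}\to\C^8\to0.$$
The element $\operatorname{diag}(1,-1,-1,1)\in K$ normalizes $H$ and interchanges $x_+$ and $x_-$. So both stalks have dimension $6$. Therefore $\dim\oH_0(\fh,V_x)\ge6$ on the two remaining orbits. Together with \eqref{=four} and \eqref{=eight}, this proves Theorem \ref{thm:C}. \qed

\begin{thebibliography}{AGKL}
\small

\bibitem[AG]{AG} A. Aizenbud, D. Gourevitch, \emph{The de-Rham theorem and Shapiro lemma for Schwartz functions on Nash manifolds}, Israel J. Math. 177 (2010).

\bibitem[AGKL]{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz, G. Liu, \emph{Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture}, Math. Z. 283 (2016), 979--992; erratum, 993--994.

\bibitem[vdBD]{vdBD} E. van den Ban, P. Delorme, \emph{Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs}, J. Funct. Anal. 80 (1988).

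\bibitem[BD]{BD} J.-L. Brylinski, P. Delorme, \emph{Vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs et prolongement m\'eromorphe d'int\'egrales d'Eisenstein}, Invent. Math. 109 (1992).

\bibitem[BO]{BO} U. Bunke, M. Olbrich, \emph{Cohomological properties of the canonical globalizations of Harish-Chandra modules}, Ann. Global Anal. Geom. 15 (1997).

\bibitem[CS]{CS} Y. Chen, B. Sun, \emph{Schwartz homologies of representations of almost linear Nash groups}, J. Funct. Anal. 280 (2021).

\bibitem[Cob]{Cob} L. Coburn, \emph{Singular integral operators and Toeplitz operators on odd spheres}, Indiana Univ. Math. J. 23 (1973).

\bibitem[EG]{EG} D. Eisenbud, S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984).

\bibitem[F\O]{FO} J. Frahm, B. \O rsted, \emph{The compact picture of symmetry-breaking operators for rank-one orthogonal and unitary groups}, Pacific J. Math. 302 (2019).

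\bibitem[HT]{HT} H. Hecht, J. Taylor, \emph{A remark on Casselman's comparison theorem}, in Geometry and Representation Theory of Real and $p$-adic Groups, Birkh\"auser, 1998, 139--146.

\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, \emph{$D$-modules, Perverse Sheaves, and Representation Theory}, Birkh\"auser, 2008.

\bibitem[Jan]{Jan} F. Januszewski, \emph{Multiplicity one for Harish-Chandra modules and automatic continuity}, arXiv:2612.49099.

\bibitem[KKS]{KKS} M. Kashiwara, T. Kawai, J. Sj\"ostrand, \emph{On a class of linear partial differential equations whose formal solutions always converge}, Ark. Mat. 17 (1979).

\bibitem[KSa]{KSa} M. Kashiwara, P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem[KSd]{KSd} M. Kashiwara, W. Schmid, \emph{Quasi-equivariant $\cD$-modules, equivariant derived category, and representations of reductive Lie groups}, in Lie Theory and Geometry, Birkh\"auser, 1994.

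\bibitem[KN]{KN} G. Kempf, L. Ness, \emph{The length of vectors in representation spaces}, in Lecture Notes in Math. 732, Springer, 1979.

\bibitem[Kn]{Kn} F. Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. 140 (1994).

\bibitem[KO]{KO} T. Kobayashi, T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).

\bibitem[KR]{KR} B. Kostant, S. Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. 93 (1971).

\bibitem[KrS]{KrS} B. Kr\"otz, H. Schlichtkrull, \emph{Finite orbit decomposition of real flag manifolds}, J. Eur. Math. Soc. 18 (2016).

\bibitem[LLY]{LLY} N. Li, G. Liu, J. Yu, \emph{A proof of Casselman's comparison theorem}, Represent. Theory 25 (2021).

\bibitem[Li]{Li} W.-W. Li, \emph{Higher localization and higher branching laws}, arXiv:2207.08994.

\bibitem[Sch]{Sch} W. Schmid, \emph{Boundary value problems for group invariant differential equations}, Ast\'erisque, hors s\'erie (1985).

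\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Multiplicity one theorems: the Archimedean case}, Ann. of Math. 175 (2012).

\bibitem[Tau]{Tau} T. Tauchi, \emph{Dimension of the space of intertwining operators from degenerate principal series representations}, Selecta Math. 24 (2018).

\bibitem[Wal]{Wal} N. Wallach, \emph{Real Reductive Groups I, II}, Academic Press, 1988, 1992.

\bibitem[XY]{XY} J. Xiao, J. Yu, \emph{A proof of Casselman's comparison conjecture}, arXiv:2611.25367.

\end{thebibliography}

\end{document}
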